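\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2cm]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}{Remark}[section]
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\lv}{\langle v\rangle}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Divergence of the Hilbert expansion]{Divergence of the Hilbert expansion for the Boltzmann equation\\ and the ionic Vlasov-Poisson-Boltzmann system}
\author{Claude}
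\date{Autonomous unpublished manuscript}

\begin{abstract}
For hard spheres, we prove that the Hilbert expansion of the Boltzmann equation and of the ionic Vlasov-Poisson-Boltzmann system diverges around every smooth flow with a nonzero temperature gradient. The coefficients grow at least factorially along a subsequence, however the fluid data of the higher orders are chosen. For analytic flows and data this rate is exact, and the series diverges in $L^1_v$ at almost every point of space-time. In that case, truncation at an order proportional to the inverse Knudsen number approximates a nonnegative solution, for a fixed short time, with an exponentially small error.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{The model and our results}
We consider
\begin{equation}\label{vpb}
\left\{\begin{aligned}
&\partial_tF+v\cdot\nabla_xF-\tau\nabla_x\phi\cdot\nabla_vF=\frac1\e Q(F,F),\\
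&\Delta\phi=e^\phi-\int_{\R^3}F\dd v,
\end{aligned}\right.
\end{equation}
where $x,v\in\R^3$, $\e$ is the Knudsen number and $\tau\in\{0,1\}$. For $\tau=1$ this is the ionic Vlasov-Poisson-Boltzmann system. For $\tau=0$ we discard the Poisson equation, set $\phi=0$, and obtain the Boltzmann equation. The hard-sphere collision operator is
\[
Q(F,G)=\iint(F'G'_*-FG_*)\dd\Pi=Q^+(F,G)-\nu[G]F,\qquad \mathrm d\Pi=|(v-v_*)\cdot\omega|\dd\omega\dd v_*.
\]
Here $\omega\in\mathbb S^2$, and primes and stars denote evaluation at $v_*$, at $v'=v-[(v-v_*)\cdot\omega]\omega$ and at $v'_*=v+v_*-v'$.

Following Hilbert \cite{Hilbert}, one looks for a solution of the form $F=\sum_{n\ge0}\e^nF_n$, $\phi=\sum_{n\ge0}\e^n\phi_n$. This gives $Q(F_0,F_0)=0$ and, for $n\ge0$,
\begin{equation}\label{hier}
\left\{\begin{aligned}
&(\partial_t+v\cdot\nabla_x)F_n-\tau\sum_{i+j=n}\nabla_x\phi_i\cdot\nabla_vF_j=\sum_{i+j=n+1}Q(F_i,F_j),\\
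&\Delta\phi_n=e^{\phi_0}A_n-\rho_n,\qquad \rho_n=\int F_n\dd v,
\end{aligned}\right.
\end{equation}
where $\sum_n\e^nA_n=\exp(\sum_{i\ge1}\e^i\phi_i)$. The leading term is a local Maxwellian,
\[
F_0=\mu=\frac{\rho_0}{(2\pi\theta_0)^{3/2}}\exp\Big\{-\frac{|v-u_0|^2}{2\theta_0}\Big\},
\]
whose parameters solve the Euler-Poisson system (the Euler system if $\tau=0$):
\begin{equation}\label{EP}
\left\{\begin{aligned}
&\partial_t\rho_0+\nabla\cdot(\rho_0u_0)=0,\qquad \partial_tu_0+u_0\cdot\nabla u_0+\rho_0^{-1}\nabla(\rho_0\theta_0)+\tau\nabla\phi_0=0,\\
&\partial_t\theta_0+u_0\cdot\nabla\theta_0+\tfrac23\theta_0\nabla\cdot u_0=0,\qquad \Delta\phi_0=e^{\phi_0}-\rho_0.
\end{aligned}\right.
\end{equation}
For $n\geq1$ the moments $U_n=\int\psi F_n\dd v$, with $\psi=(1,v,|v|^2)$, solve linear hyperbolic systems, and their initial or boundary data are free.

By a \emph{Hilbert expansion} on an open set $\Omega\subset\R\times\R^3$ we mean a real smooth solution $[F_n,\phi_n]_{n\ge0}$ of \eqref{hier} with $\rho_0,\theta_0>0$, such that each $h_n=F_n/\mu$ and its derivatives grow at most polynomially in $v$, locally uniformly in $\Omega$. Over a compact subset of $\Omega$, all the $F_n$ then extend holomorphically to one strip $|\im v|<\sigma_0$; see Proposition \ref{fixed}.

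Li and Wang \cite{LW} justified finite truncations of this series for $\tau=1$. We ask whether the full series converges, and how accurate its truncations can be made.

\medskip
\noindent\textbf{Notations.} We write $z=(t,x)$, $\lv=(1+|v|^2)^{1/2}$, $\hat v=v/|v|$ and $\nu=\nu[\mu]$. We set
\[
\varpi_{k,\beta}=\lv^ke^{\beta|v|^2},\qquad D_0=\partial_t+v\cdot\nabla_x-\tau\nabla_x\phi_0\cdot\nabla_v.
\]
The positive constants $c$ and $C$ may change from line to line.

\medskip
Our main result is the following.

\begin{theorem}\label{thm1}
Let $[F_n,\phi_n]$ be a Hilbert expansion on $\Omega$ with $\nabla_x\theta_0\not\equiv0$. Fix any $a>0$. Take $\sigma=0$ if $\tau=0$, and any $\sigma>0$ if $\tau=1$. Define
\[
\cN_n=\sup_{z\in\Omega,\ |\im v|\le\sigma}e^{a|\re v|^2}|F_n(z,v)|+\sup_\Omega|\nabla_x\phi_n|\in[0,\infty].
\]
Then
\[
\limsup_{n\to\infty}\big(\cN_n/n!\big)^{1/n}>0.
\]
In particular, the Hilbert series diverges in this norm for every $\e\ne0$.
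\end{theorem}

For analytic flows the rate is sharp, and the divergence is visible in a much weaker norm.

\begin{theorem}\label{thm2}
Let $[\rho_0,u_0,\theta_0,\phi_0]$ be a solution of \eqref{EP}, with $\rho_0,\theta_0\ge c>0$, that extends to a bounded holomorphic function on $\{|t|<r,\ |\im x|<r\}$. Let $U_n^{\rm in}$, $n\ge1$, be real on $\R^3$ and holomorphic on $\{|\im x|<r\}$, with $|U_n^{\rm in}|\le C^nn!$. Then for some $T>0$ there is a Hilbert expansion on $(-T,T)\times\R^3$ with $U_n(0)=U_n^{\rm in}$ and
\begin{equation}\label{gevrey}
|F_n|\le C^n(|v|^2+n)^n\mu,\qquad |\phi_n|+|\nabla_x\phi_n|\le C^nn!,\qquad n\ge1.
\end{equation}
If $\nabla_x\theta_0\not\equiv0$, then for almost every $(t,x)\in(-T,T)\times\R^3$,
\begin{equation}\label{ae}
0<\limsup_{n\to\infty}\Big(\frac1{n!}\int_{\R^3}|F_n(t,x,v)|\dd v\Big)^{1/n}<\infty.
\end{equation}
\end{theorem}

\begin{theorem}\label{thm3}
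For the expansion of Theorem \ref{thm2} there are $\delta,a,c,T_1>0$ with the following property. Set
\[
[F^{\rm app},\phi^{\rm app}]=\sum_{n\le\delta/\e}\e^n[F_n,\phi_n].
\]
For all small $\e>0$, the system \eqref{vpb} has a solution $F^\e\ge0$ on $[0,T_1]$, Lipschitz in $(x,v)$, with initial datum $\max\{F^{\rm app}(0),0\}$ and
\[
\sup_{0\le t\le T_1}\Big\{\big\|e^{a|v|^2}(F^\e-F^{\rm app})\big\|_{L^\infty_{x,v}}+\|\phi^\e-\phi^{\rm app}\|_{C^2_x}\Big\}\le e^{-c/\e}.
\]
\end{theorem}

\begin{rem}
Theorem \ref{thm1} is local. It assumes no smallness, analyticity or sign condition, and it covers steady flows and flows in bounded domains. No choice of data for the $U_n$ restores convergence.

The flows used in \cite{LW} are irrotational, tend to $[\rho_0,u_0]=[1,0]$ at spatial infinity, and satisfy $\theta_0=K\rho_0^{2/3}$. If $\nabla_x\theta_0$ vanishes on a time interval, then $\rho_0=1$ and $\nabla\cdot u_0=0$ there, and so $u_0=0$. Thus the expansion of \cite{LW}, continued to all orders, diverges for every smooth flow of that class other than the constant state.
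\end{rem}

\begin{rem}
The hypothesis on $\nabla_x\theta_0$ cannot simply be dropped, since the series of a global Maxwellian terminates. We do not decide the case of a shear flow at uniform temperature, and we make no claim about the Chapman-Enskog series. When $\tau=1$, the arbitrarily thin complex strip in Theorem \ref{thm1} is used only to control $\nabla_vF$. Theorem \ref{thm2} removes it for analytic flows.
\end{rem}

\subsection{Previous works}
\subsubsection{Truncated Hilbert expansions}
Grad \cite{Grad1} studied the asymptotic character of the expansion. Nishida \cite{Nishida} proved the Euler limit for analytic data near equilibrium, and Caflisch \cite{Caflisch} justified a finite truncation around any smooth Euler flow. Guo, Jang and Jiang \cite{GJJ} did so by the $L^2$--$L^\infty$ method, which Guo and Jang \cite{GJ} extended to the Vlasov-Poisson-Boltzmann system for electrons.

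For ions, Li and Wang \cite{LW} expanded around the global flows of Guo and Pausader \cite{GP}, for times up to $\e^{-m}$ with $m<1/2$. Ye, Zhou and Wu \cite{YZW} treated all cutoff potentials. The order of truncation in these works is fixed, and the error is a power of $\e$. Theorem \ref{thm3} gives exponential accuracy, but on a shorter time interval than \cite{LW}.

\subsubsection{The full series}
For the linearized hard-sphere equation, McLennan \cite{McLennan} showed that the Chapman-Enskog series converges at small wave numbers; see also Ellis and Pinsky \cite{EP}. Divergence of that series has been found for explicitly solvable flows of the BGK model. Santos, Brey and Dufty \cite{SBD} treated uniform shear flow. Santos, Brey, Kim and Dufty \cite{SBKD} treated the distribution function in steady heat flow, which is the closest precedent for the mechanism used here. The Hilbert series of the nonlinear Boltzmann equation is widely believed to be only asymptotic, but we know of no earlier proof of its divergence around general flows.

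\subsection{Main difficulties and our strategies in the proof}
\subsubsection{The source of divergence}
It is classical that the expansion is not uniform in $v$. Set
\begin{equation}\label{k}
\mathbf k=\frac{\nabla_x\theta_0}{4\pi\rho_0\theta_0^2}.
\end{equation}
When $\zeta=\e|v|^2$ is of order one, the equation for $h=F/\mu$ formally reduces to
\begin{equation}\label{model}
(1+\zeta\,\mathbf k\cdot\hat v)\,h=\frac1\nu\iint\mu_*h'h'_*\dd\Pi.
\end{equation}
The right side is positive as long as $h$ is, while the factor on the left vanishes at $\zeta=1/|\mathbf k|$ in one direction. So $h$ cannot remain bounded. This suggests $h_n\approx(-|v|^2\mathbf k\cdot\hat v)^n$, which gives $n!$ after multiplication by $\mu$.

\subsubsection{Excluding cancellations}
This picture describes $h_n$ for fixed $n$ as $|v|\to\infty$. But $F_n$ is concentrated where $|v|^2$ is comparable to $n$. There the derivatives, the gain term and the free moments could all cancel the leading behavior.

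We therefore argue by contradiction. If the coefficients grow more slowly than factorially, the sum of the first $N$ terms is an extremely accurate solution for all \emph{complex} $\e=O(1/N)$. A barrier for real $\e$ and Liouville's theorem for subharmonic functions then give $|h|\le e^{o(N)}$ for $|v|^2=O(N)$.

The main step, Lemma \ref{step}, improves this to $|h|\le C$. For each $v$ the transport equation gives no control along a curve of values of $\e$. We cross that curve by using holomorphy in $\e$. A convex weight, in the spirit of Carleman estimates, makes the gain term smaller than the resulting loss. Once $h$ is bounded, \eqref{model} can be justified, and it gives the contradiction.

\subsubsection{The upper bounds}
For analytic flows we combine the norms of Nagumo \cite{Nagumo} with the weights $(|v|^2+bn)^n$. In these weights the linearized collision operator is invertible uniformly in $n$. Exponential accuracy then follows by the standard device of truncating near the smallest term.

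\subsection{Outline of the paper}
Section \ref{sec2} treats coefficients of fixed order. Section \ref{sec3} bounds the truncated series under the hypothesis of slow growth, and Section \ref{sec4} proves Theorem \ref{thm1}. Theorems \ref{thm2} and \ref{thm3} are proved in Sections \ref{sec5} and \ref{sec6}. The appendices state the known results that we use.

\section{Coefficients of the Hilbert Expansion}\label{sec2}

For fixed $v,v_*$, the measure $|(v-v_*)\cdot\omega|\dd\omega$ has mass $2\pi|v-v_*|$. Let $\mathbb E$ be the average with respect to it. Under $\mathbb E$, the point $v'$ is uniformly distributed on the sphere with diameter $[v,v_*]$, and $v'_*$ is its antipode. Hence each coordinate of $v'$ is uniformly distributed on an interval of length $|v-v_*|$. Likewise, $|v'|^2$ is uniformly distributed on a subinterval of $[0,E]$ centered at $E/2$, where $E=|v|^2+|v_*|^2$. It follows that
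\begin{equation}\label{convex}
\mathbb E\,\Phi(|v'|^2)\le\frac1E\int_0^E\Phi(s)\dd s\qquad\text{for convex }\Phi.
\end{equation}
It also follows that $\int\langle v'\rangle^{-2}|(v-v_*)\cdot\omega|\dd\omega\le C$. Since $\lv^k\le C(\langle v'\rangle^k+\langle v'_*\rangle^k)$, we obtain
\begin{equation}\label{Qplus}
\|\varpi_{k,\beta}Q^+(f,g)\|_\infty\le C_{k,\beta}\|\varpi_{k,\beta}f\|_\infty\|\varpi_{k,\beta}g\|_\infty,\qquad k\ge2,\ \beta>0.
\end{equation}

Let $\pp=(\rho,u,\theta)$ range over a small complex neighborhood of a compact set $\mathcal P\subset(0,\infty)\times\R^3\times(0,\infty)$. The Maxwellian $\mu$ with parameters $\pp$ satisfies $|\mu|\le Ce^{-\beta_0|v|^2}$ for some $\beta_0>0$. Define
\[
\Gamma(f,g)=\iint\mu_*(f'g'_*-fg_*)\dd\Pi,\qquad \cL h=-\Gamma(h,1)-\Gamma(1,h),\qquad \cA_\pp h=\cL h+\psi\cdot\int\psi\mu h\dd v.
\]
Fix $b\ge\max\{1,8/\beta_0\}$ so large that $\nu[\mu e^{|\cdot|^2/b}]\le1.1\,\nu$ for $\pp\in\mathcal P$. Let $W_n(v)=(|v|^2+bn)^n$ and $W_0=1$. Let $X_n$ be the space of continuous functions with $\|h\|_n=\sup|h|/W_n<\infty$. For $n=i+j\ge1$,
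\begin{equation}\label{W}
W_n(v)\ge(1+|v|^2/b)W_n(0),\qquad \binom ni W_i(v)W_j(w)\le(|v|^2+|w|^2+bn)^n\le W_n(v)\,e^{|w|^2/b}.
\end{equation}
By conservation of energy,
\begin{equation}\label{Gamma}
|\Gamma(f,g)|\le C\binom ni^{-1}\lv W_n\,\|f\|_i\|g\|_j.
\end{equation}

\begin{lemma}\label{inverse}
On a complex neighborhood of $\mathcal P$ independent of $n\ge2$, the operator $\cA_\pp:X_n\to\lv X_n$ is invertible. Its inverse is holomorphic in $\pp$ and bounded uniformly in $n$.
\end{lemma}
\begin{proof}
Let first $\pp\in\mathcal P$. By \eqref{convex} and \eqref{W},
\[
\iint\mu_*\big(W_n(v')+W_n(v'_*)\big)\dd\Pi\le2.2\Big(\frac1{n+1}+\frac b{|v|^2}\Big)\nu W_n.
\]
The other terms of $(\nu-\cA_\pp)h$ are bounded by $C\lv^2W_n(0)\|h\|_n\le CW_n\|h\|_n$. Since $\nu\ge c\lv$, there is $R$ independent of $n$ with
\begin{equation}\label{contract}
|(\nu-\cA_\pp)h|\le\tfrac56\,\nu W_n\|h\|_n\qquad\text{for }|v|\ge R.
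\end{equation}

For $s\in[0,1]$, let $h\in X_n$ solve $((1-s)\nu+s\cA_\pp)h=g$. By Proposition \ref{grad}, this operator is positive definite on $L^2(\mu\dd v)$, uniformly in $s$. So $\|h\|_{L^2(\mu)}\le CW_n(0)\|g/\lv\|_n$. The kernel bound in the same proposition gives $|h|\le CW_n(0)\|g/\lv\|_n$ for $|v|\le R$. Together with \eqref{contract}, this yields $\|h\|_n\le C\|g/\lv\|_n$. The method of continuity in $s$ gives invertibility.

By \eqref{W}, the map $\pp\mapsto\cA_\pp$ is holomorphic in operator norm, with bounds independent of $n$. A Neumann series completes the proof.
\end{proof}

The estimate \eqref{contract} fails for $n=1$, because $|v|^2$ is a collision invariant. This case is handled by symmetry. Set
\[
H_1=\cA_{(1,0,1)}^{-1}\big(\tfrac12(|v|^2-5)v\big),\qquad H_2=\cA_{(1,0,1)}^{-1}\big(v\otimes v-\tfrac13|v|^2I\big).
\]

\begin{lemma}\label{first}
For $l=1,2$, the map $\pp\mapsto H_l((\cdot-u)/\sqrt\theta)$ extends to a bounded holomorphic map from a complex neighborhood of $\mathcal P$ into $X_1$.
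\end{lemma}
\begin{proof}
By scaling and translation, this function equals $\cA_\pp^{-1}$ applied to a cubic or quadratic polynomial. Lemma \ref{inverse} extends it with values in $X_2$. It remains to bound it for large $|v|$.

Let $Y$ be a spherical harmonic of degree $l$. When $u=0$, the operator $\cA_\pp$ preserves the functions $h=\alpha(|v|)Y(\hat v)$, and each component of $H_l$ has this form. Averaging over rotations about $\hat v$ gives
\[
\iint\mu_*h'\dd\Pi=Y(\hat v)\iint\mu_*\,\alpha(|v'|)P_l(\hat v\cdot\hat v')\dd\Pi,
\]
where $P_l$ is the Legendre polynomial. As $|v|\to\infty$, the ratio $s=|v'|^2/|v|^2$ becomes uniformly distributed on $[0,1]$, and $\hat v\cdot\hat v'\approx\sqrt s$. Now $2\int_0^1s|P_l(\sqrt s)|\dd s<1$. So on this subspace \eqref{contract} holds for $n=1$, with another constant less than one. The proof of Lemma \ref{inverse} then applies for $u=0$ and complex $\theta$ near $1$.

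Take $\theta=\lambda^{-2}$. For the radial profile $\alpha$ of $H_l$, we find that $\lambda\mapsto\alpha(\lambda s)$ is holomorphic near $\lambda=1$ and bounded by $C(1+s^2)$, uniformly in $s>0$. Thus $\alpha$ extends to a sector around the positive axis, with quadratic growth. Let $w=(v-u)/\sqrt\theta$, with $|v|$ large and $\pp$ close to $\mathcal P$. Then $\sqrt{w\cdot w}$ lies in this sector, and its modulus is comparable to $|v|$. The bound follows.
\end{proof}

Now take $\pp=[\rho_0,u_0,\theta_0](z)$. The first equation of \eqref{hier} reads $\cL h_{n+1}=g_n$, where
\begin{equation}\label{gn}
g_n=-D_0h_n-h_nD_0\log\mu+\tau\sum_{i=1}^n\nabla_x\phi_i\cdot(\nabla_v+\nabla_v\log\mu)h_{n-i}+\sum_{i=1}^n\Gamma(h_i,h_{n+1-i}).
\end{equation}
With $\mathsf G=\int\psi\otimes\psi\,\mu\dd v$, it is equivalent to $\int\psi\mu g_n\dd v=0$ together with
\begin{equation}\label{split}
h_{n+1}=h_{n+1}^\perp+\psi\cdot\mathsf G^{-1}U_{n+1},\qquad h_{n+1}^\perp=\cA_\pp^{-1}g_n.
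\end{equation}
For $n=0$, the system \eqref{EP} gives the familiar formula
\begin{equation}\label{h1}
h_1^\perp=-\frac{\nabla\theta_0\cdot H_1(w)}{\rho_0\theta_0}-\frac{\nabla u_0:H_2(w)}{\rho_0\sqrt{\theta_0}},\qquad w=\frac{v-u_0}{\sqrt{\theta_0}}.
\end{equation}
Since $Q$ commutes with translations, we have, for real $y$,
\begin{equation}\label{shift}
h^\perp_{n+1}(z,\cdot+y)=\cA^{-1}_{(\rho_0,u_0-y,\theta_0)}\,g_n(z,\cdot+y).
\end{equation}
This formula extends $h^\perp_{n+1}$ holomorphically to small complex $y$ whenever $g_n$ so extends.

\begin{proposition}\label{fixed}
For each compact subset of $\Omega$ there is $\sigma_0>0$ such that every $h_n$ is holomorphic in $|\im v|<\sigma_0$. On smaller strips,
\begin{equation}\label{fixedbound}
|\partial_{z,v}^\gamma h_n|\le C_{n,\gamma}\langle\re v\rangle^{2n}.
\end{equation}
\end{proposition}
\begin{proof}
We show that $(z,y)\mapsto h_n(z,\cdot+y)\in X_n$ is smooth in $z$ and holomorphic in $|y|<\sigma_0$. For $n=1$ this follows from \eqref{split}, \eqref{h1} and Lemma \ref{first}. If it holds up to order $n$, then \eqref{Gamma} and \eqref{gn} give the same property for $g_n$, with values in $\lv X_{n+1}$. Lemma \ref{inverse}, \eqref{split} and \eqref{shift} complete the induction.
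\end{proof}

\section{$L^\infty$ Estimates for the Truncated Series}\label{sec3}

In this section and the next, we suppose that Theorem \ref{thm1} fails:
\begin{equation}\label{slow}
\cN_n^{1/n}=o(n).
\end{equation}
Fix $z_0$ with $\nabla_x\theta_0(z_0)\ne0$, and a closed ball $B$ centered at $z_0$ with $2B\subset\Omega$. We restrict everything to $2B$. After decreasing $a$ and $\sigma$, we may assume that every $\cN_n$ is finite and that $a<1/(2\max\theta_0)$.

For real $N\ge1$ and \emph{complex} $\e$, set
\[
F=F^N=\sum_{n\le N}\e^nF_n,\qquad \phi=\sum_{n\le N}\e^n\phi_n,\qquad h=h^N=F^N/\mu,\qquad \cG=\iint\mu_*h'h'_*\dd\Pi.
\]
With $D=\partial_t+v\cdot\nabla_x-\tau\nabla_x\phi\cdot\nabla_v$, define the residual $\cE$ by
\begin{equation}\label{res}
\e DF+\nu[F]F=Q^+(F,F)+\cE.
\end{equation}

\subsection{A subexponential bound}

\begin{lemma}\label{crude}
Let $K\ge1$. For $N$ large and $|\e|\le K/N$,
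\begin{equation}\label{near}
|F-\mu|\le C|\e|e^{-a|\re v|^2}\quad(|\im v|\le\sigma),\qquad |\nabla_x\phi|\le C,
\end{equation}
with $C$ independent of $K$. Moreover, for real $v$ and $N\le N'\le2N$,
\begin{equation}\label{small}
|\cE|+|F^{N'}-F^N|\le e^{-KN}\lv e^{-a|v|^2}.
\end{equation}
\end{lemma}
\begin{proof}
Fix $K'\ge K$. By \eqref{slow}, for $N$ large we have $|\e|\cN_n^{1/n}\le\frac12$ whenever $1\le n\le2N$ and $|\e|\le K'/N$. Hence
\[
\sum_{1\le n\le2N}|\e|^n\cN_n\le|\e|\sum_{n\ge1}2^{1-n}\cN_n^{1/n}\le C|\e|,
\]
which proves \eqref{near}.

If $\tau=1$, Cauchy's estimate gives $|\nabla_vF_n|\le C\cN_n\lv e^{-a|v|^2}$. In \eqref{res}, use \eqref{hier} to substitute for $(\partial_t+v\cdot\nabla_x)F_n$. This gives
\[
|\cE|\le C\lv e^{-a|v|^2}\Big(\sum_{n\le N+1}|\e|^n\cN_n\Big)^2\le C\lv e^{-a|v|^2}\qquad\text{for }|\e|\le K'/N.
\]
Both $\cE$ and $F^{N'}-F^N$ are polynomials in $\e$ that vanish at $0$ to order greater than $N$. The Schwarz lemma with $K'=Ke^{K+1}$ proves \eqref{small}.
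\end{proof}

We have $1/\mu\le Ce^{C|v|^2}$, and $K$ in \eqref{small} is arbitrary. So $\cE/\mu$ and $h^{N'}-h^N$ are bounded by $e^{-N}$ when $|\e|=O(1/N)$ and $|v|^2=O(N)$.

\begin{lemma}\label{subexp}
Let $K,\eta>0$. For $N$ large,
\[
|h|\le e^{\eta N}\qquad\text{if }|\e|\le K/N,\ z\in B,\ |v|^2\le KN.
\]
\end{lemma}
\begin{proof}
\emph{Step 1. Real $\e$.} Fix $z_1\in B$ and $a<\beta<1/(2\theta_0(z_1))$. We claim that there are $c,C>0$ and a neighborhood of $z_1$ on which, for each $\xi>0$, $\e=\xi/N$ and all $N\ge N(\xi)$,
\begin{equation}\label{barrier}
|F|\le C\big(e^{-\beta|v|^2}+e^{-cN/\xi}\big).
\end{equation}
Choose a small closed ball $B_1$ with center $z_1$ and radius $\varrho$, and a constant $A$, such that $\mu\le A/\varpi_{2,\beta}$ and $|F|\le A/\varpi_{2,a/2}$ on $B_1$. For $0\le s\le s_0$, put
\[
\bar F_s=A\Big(\frac1{\varpi_{2,\beta}}+\frac{e^{-s(\varrho^2-|z-z_1|^2)/\e}}{\varpi_{2,a/2}}\Big),\qquad Y_s=\frac{|F|}{\bar F_s}.
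\]
Then $Y_0\le1$, and $Y_s\le1$ on $\partial B_1$. The number $\sup Y_s$ is continuous in $s$.

By \eqref{Qplus}, $Q^+(\bar F_s,\bar F_s)\le C\bar F_s$. By \eqref{small}, $|\cE|\le\bar F_s$ for large $N$. By \eqref{near}, $\nu[F]\ge c\lv$. Also $\e|D\bar F_s|\le C(s_0+\e)\lv\bar F_s$. Fix $s_0$ small, independently of $\xi$. If $\sup Y_s\le3$, then \eqref{res} gives
\[
\e DY_s+c\lv Y_s\le C.
\]
So there is a fixed $R$ such that $Y_s$ decreases along characteristics wherever $Y_s\ge2$ and $|v|\ge R$. For $|v|\le R$ and large $N$, \eqref{near} gives $Y_s\le2$. Every backward characteristic leaves $B_1$, so $\sup Y_s\le2$. By continuity in $s$, we conclude that $Y_{s_0}\le2$. This proves \eqref{barrier} on $\frac12B_1$.

\emph{Step 2. Complex $\e$.} Suppose that the lemma fails along $N_k\to\infty$, at points $\e=\xi_k/N_k$, $z_k$ and $v_k$. We may assume that $z_k\to z_1$ and that $\xi_k$ converges. The functions
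\[
u_k(\xi)=N_k^{-1}\log|h^{N_k}(\xi/N_k,z_k,v_k)|
\]
are subharmonic on $\C$, with $u_k(0)=0$. By \eqref{near}, on each compact set they are eventually bounded above by a constant that does not depend on the set. By Proposition \ref{psh}, a subsequence converges to a subharmonic function $u$ that is bounded above on $\C$. So $u$ is constant, and $u\ge\limsup u_k(\xi_k)\ge\eta$.

On the other hand, \eqref{barrier} gives
\[
\limsup_ku_k(\xi)\le K\Big(\frac1{2\theta_0(z_1)}-\beta\Big)\qquad\text{for }0<\xi<\frac c{K\beta}.
\]
The right side is less than $\eta$ if $\beta$ is close to $1/(2\theta_0(z_1))$. An interval is not polar, so this contradicts Proposition \ref{psh}.
\end{proof}

As a consequence, fast collision partners are negligible. For $K,\eta>0$ and large $N$,
\begin{equation}\label{tail}
\iint_{|v_*|^2\ge\eta N}\mu_*|h'h'_*|\dd\Pi\le e^{-cN}\qquad\text{if }|\e|\le K/N,\ z\in B,\ |v|^2\le KN.
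\end{equation}
Indeed, \eqref{near} gives $\mu_*|h'h'_*|=|F'F'_*|/\mu\le e^{CN-a|v_*|^2}$. This handles $|v_*|^2\ge K'N$ for a large fixed $K'$. On the remaining range we use Lemma \ref{subexp} and $\mu_*\le Ce^{-\beta_0|v_*|^2}$.

\subsection{A uniform bound}
Let $\chi(z)=\chi_0|z-z_0|^2$, with $\chi_0>0$ so small that $\chi\le\beta_0/4$ on $B$. Define
\[
M(N,\zeta)=\sup\Big\{|h^N(\e,z,v)|\,e^{-\chi(z)|v|^2}:\ |\e|\le\zeta/N,\ z\in B,\ |v|^2\le N\Big\}.
\]

\begin{lemma}\label{step}
For all $A,K\ge1$ there are $A'$ and $N_0$ such that, for $N\ge N_0$ and $0<\zeta\le K$,
\[
M(N,\zeta)\le A\quad\Longrightarrow\quad M\big(\tfrac54N,\tfrac98\zeta\big)\le A'.
\]
\end{lemma}
\begin{proof}
We use a large parameter $p$, and take $N$ large depending on $p$. The constants $c$ and $C$ may depend on $A$ and $K$, but not on $p$, $N$ or $\zeta$.

\emph{Step 1. The weight.} On $[0,4]$, define
\[
\ell(s)=\max\Big\{\frac{3/2-s}{\sqrt p},\ \sqrt{\frac pN}\Big\},\qquad f''=\ell^{-2},\quad f'(0)=\frac{2p}3,\quad f(0)=0.
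\]
Thus $f(s)=-p\log(1-2s/3)$ for $s\le\frac32-pN^{-1/2}$, and $f''=N/p$ afterwards. Since $f''$ is nondecreasing, we find
\begin{equation}\label{f}
f(\tfrac54)=p\log6,\qquad f(\tfrac74)\ge\frac N{32p},\qquad \frac{\sqrt p}{\ell}\le f'\le\frac6{\ell^2}\le\frac{6N}p.
\end{equation}
In particular $f''\le(f')^2/p$. So $(e^f/f')'\ge e^f/2$, and
\begin{equation}\label{intf}
\int_0^se^f\le\frac{2e^{f(s)}}{f'(s)}.
\end{equation}

Write $\e=\zeta\xi/N$ with $|\xi|\le1$. Fix a smooth function $0\le\kappa(\xi)\le1$, equal to $0$ for $|\xi|\le0.9$ and to $1$ for $|\xi|\ge0.95$. Set
\[
S=\frac{|v|^2}N+2\kappa(\xi),\qquad \Psi=f(S)+\chi(z)|v|^2,\qquad \mm=\max_{|\xi|\le1,\ z\in B,\ |v|^2\le2N}|h^N|e^{-\Psi}.
\]
It suffices to prove $\mm\le A$. Indeed, this gives $|h^N|e^{-\chi|v|^2}\le6^pA$ for $|\xi|\le0.9$ and $|v|^2\le\frac54N$. By \eqref{small}, the lemma then holds with $A'=6^pA+1$.

\emph{Step 2. The maximum point.} Suppose that $\mm>A$, and that the maximum is attained at $(\xi^*,z^*,v^*)$. Let $S^*$ and $\Psi^*$ be the values of $S$ and $\Psi$ there. The hypothesis forces $|v^*|^2>N$. Lemma \ref{subexp} and \eqref{f} then force $S^*<\frac74$ and $z^*\in\frac12B$. In particular, $|\xi^*|<0.95$ and $|v^*|^2<\frac74N$. Since $\Psi$ does not depend on $\xi$ for $|\xi|\le0.9$, the maximum modulus principle allows us to assume $|\xi^*|\ge0.9$.

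From now on $\ell$ means $\ell(S^*)$, so that
\begin{equation}\label{ell}
\sqrt{p/N}\le\ell\le2/\sqrt p.
\end{equation}
We work on the set
\[
\mathcal R=\big\{(\xi,s):|\xi-\xi^*|\le\ell,\ |s|\le N^{-1/2}\big\},\qquad z=z(s)=z^*+s\,\frac{(1,v^*)}{|v^*|},\quad v=v^*.
\]
On $\mathcal R$ we have $|S-S^*|\le C\ell$. The function $\ell(\cdot)$ is $p^{-1/2}$-Lipschitz, so $\ell/2\le\ell(S)\le2\ell$. By \eqref{f}, the second derivatives of $\Psi$ are $O(\ell^{-2})$ in $\xi$ and $O(N)$ in $s$, and the mixed ones vanish. Hence there are $\Lambda\in\C$ and $\lambda\in\R$ such that
\begin{equation}\label{affine}
\Psi=\Psi^*+\re\big(\Lambda(\xi-\xi^*)\big)+\lambda s+O(1)\qquad\text{on }\mathcal R.
\end{equation}
Therefore the function
\[
g(\xi,s)=\mm^{-1}\,h(\e,z(s),v^*)\,e^{-\Psi^*-\Lambda(\xi-\xi^*)-\lambda s}
\]
is holomorphic in $\xi$, and satisfies $|g|\le C$ on $\mathcal R$ and $|g(\xi^*,0)|=1$.

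\emph{Step 3. The source terms.} We estimate $\cG$ on $\mathcal R$. By \eqref{tail} we may restrict to $|v_*|^2\le N/4$. By symmetry, at the cost of a factor $2$, we may also restrict to $|v'_*|\le|v'|$. Then $|v'_*|^2\le N$ and $|v'|^2\le2N$. We apply the hypothesis at $v'_*$ and the definition of $\mm$ at $v'$:
\[
|h'h'_*|\le A\mm\,e^{\chi(|v|^2+|v_*|^2)}e^{f(S')},\qquad S'=|v'|^2/N+2\kappa(\xi).
\]
The function $e^f$ is convex, and $|v|^2\ge N$. By \eqref{convex}, \eqref{intf} and \eqref{f},
\[
\mathbb E\,e^{f(S')}\le\int_0^{S+|v_*|^2/N}e^f\le\frac{2}{f'(S)}\,e^{f(S)+6|v_*|^2/p}\le\frac{4\ell}{\sqrt p}\,e^{f(S)+6|v_*|^2/p}.
\]
For large $p$, the factor $e^{(\chi+6/p)|v_*|^2}$ is absorbed by $\mu_*$. Since $\mm e^\Psi\ge1$, the exponentially small terms are absorbed too, and
\begin{equation}\label{gain}
|\cG|+|\cE/\mu|\le C|v|\,\frac\ell{\sqrt p}\,\mm e^\Psi.
\end{equation}

If $\tau=1$, we also need to bound $\nabla_vh$. By \eqref{f}, $|\nabla_v\Psi|\le C\sqrt N$ and $|\nabla_v^2\Psi|\le C$. For a fixed point of $\mathcal R$, consider
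\[
y\mapsto\mm^{-1}h(\e,z,v^*+y)\,e^{-\Psi-y\cdot\nabla_v\Psi},\qquad|y|\le\sigma.
\]
This holomorphic function is bounded by $C$ for real $y$. By \eqref{near}, it is bounded by $e^{CN}$ for complex $y$. Proposition \ref{twoconst} gives $|\nabla_vh|\le CN\mm e^\Psi$. Therefore
\begin{equation}\label{field}
\big|\e\nabla_x\phi\cdot(\nabla_vh+h\nabla_v\log\mu)\big|\le C\mm e^\Psi\le C|v|N^{-1/2}\mm e^\Psi.
\end{equation}

\emph{Step 4. An ordinary differential equation.} On $\mathcal R$ we have $\partial_t+v\cdot\nabla_x=|v|\partial_s$. By \eqref{near} and the smoothness of the flow,
\[
\frac{\nu[F]}{|v|}=2\pi\rho_0(z^*)+O(N^{-1/2}),\qquad \e\,\partial_s\log\mu=\e\,\partial_s\log\mu\big|_{s=0}+O(N^{-1/2}).
\]
Divide \eqref{res} by $|v|\mu$, and use \eqref{affine}, \eqref{gain} and \eqref{field}. By \eqref{ell}, $N^{-1/2}\le\ell/\sqrt p$. We obtain, for a real constant $\alpha$,
\begin{equation}\label{ode}
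\Big|\partial_sg+\Big(\frac{2\pi\rho_0(z^*)N}{\zeta\xi}+\alpha\Big)g\Big|\le\frac C{\sqrt p}\cdot\frac{N\ell}\zeta\qquad\text{on }\mathcal R.
\end{equation}

On the circle $\xi=\xi^*+\ell e^{i\vartheta}$, the real part of the coefficient in \eqref{ode} equals
\[
\text{const}+\frac{2\pi\rho_0(z^*)}{|\xi^*|^2}\,\frac{N\ell}\zeta\big(\cos(\vartheta-\vartheta_0)+O(\ell)\big).
\]
According to the sign of the constant, its modulus is at least $cN\ell/\zeta$ on one of the two arcs $\pm\cos(\vartheta-\vartheta_0)\ge\frac12$. For $\xi$ on that arc, integrate \eqref{ode} to $s=0$. Start from $s=-N^{-1/2}$ if the real part is positive, and from $s=N^{-1/2}$ if it is negative. Since $\sqrt N\ell/\zeta\ge\sqrt p/K$,
\[
|g(\xi,0)|\le Ce^{-c\sqrt p}+Cp^{-1/2}\le Cp^{-1/2}.
\]
The arc is one third of the circle, and $\log|g(\cdot,0)|$ is subharmonic. Hence
\[
0=\log|g(\xi^*,0)|\le C-\tfrac16\log p.
\]
This is false for large $p$. So $\mm\le A$.
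\end{proof}

\begin{proposition}\label{bounded}
There is a sequence $N_k\to\infty$ such that $\limsup_kM(N_k,K)<\infty$ for every $K$.
\end{proposition}
\begin{proof}
Let $A'$ and $N_0$ be given by Lemma \ref{step} for $A=2$ and $K=1$. Increase $N_0$ so that $(A'+2)(8/9)^{N_0}\le\frac12$, and put $N_k=(5/4)^kN_0$. By \eqref{fixedbound}, there is $c_0\in(0,1)$ such that
\begin{equation}\label{taylor}
|h^{N_0}|\le\tfrac32\qquad\text{whenever }z\in B\text{ and }|\e|\lv^2\le3c_0.
\end{equation}
In particular, $M(N_0,c_0)\le2$.

Suppose that $M(N_k,c_0)\le2$. Then $M(N_{k+1},\frac98c_0)\le A'$. The polynomial $h^{N_{k+1}}-h^{N_0}$ vanishes at $\e=0$ to order greater than $N_0$. By \eqref{taylor} and the Schwarz lemma,
\[
M(N_{k+1},c_0)\le\tfrac32+(A'+\tfrac32)(8/9)^{N_0}\le2.
\]
So $M(N_k,c_0)\le2$ for all $k$. Applying Lemma \ref{step} $j$ times, we get $\limsup_kM(N_k,(9/8)^jc_0)<\infty$ for every $j$.
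\end{proof}

\section{Divergence of the Expansion}\label{sec4}

We now work at $z=z_0$, where $\chi=0$ and the vector $\mathbf k$ of \eqref{k} is not zero. Let $N=N_k\to\infty$ and $\bar\e=4/(|\mathbf k|N)$. By Proposition \ref{bounded},
\begin{equation}\label{bd}
|h|\le C\qquad\text{for }|\e|\le2\bar\e,\ |v|^2\le N.
\end{equation}
Write $\zeta=\bar\e|v|^2$. Cauchy's estimate gives $|\bar\e^nh_n|\le C2^{-n}$ for $n\le N$ and $|v|^2\le N$. Use this for large $n$, and \eqref{fixedbound} for the finitely many others. We find $\zeta_0\in(0,1/|\mathbf k|)$ such that, for large $N$,
\begin{equation}\label{start}
h(\bar\e,z_0,v)\ge\tfrac12\qquad\text{if }\zeta\le\zeta_0.
\end{equation}

\emph{Step 1. The limiting equation.} For $\zeta_0\le\zeta\le2/|\mathbf k|$, consider
\[
J(\e,v)=(1+\e|v|^2\,\mathbf k\cdot\hat v)\,h-\cG/\nu.
\]
Here $|v|^2\le N/2$. By \eqref{bd} and \eqref{tail}, $J$ is bounded for $|\e|\le2\bar\e$. Its Taylor coefficients in $\e$ are $J_0=0$ and, for $1\le n\le N$,
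\[
J_n=h_n+|v|^2\,\mathbf k\cdot\hat v\,h_{n-1}-\frac1\nu\sum_{i+j=n}\iint\mu_*h_i(v')h_j(v'_*)\dd\Pi.
\]
We have $\nu=2\pi\rho_0|v|+O(1)$ and $D_0\log\mu=|v|^2v\cdot\nabla_x\theta_0/(2\theta_0^2)+O(|v|^2)$. So the equation $\cL h_n=g_{n-1}$ and the bounds \eqref{fixedbound} give $|J_n|\le C_n|v|^{2n-1}$. For every fixed $n_1$, it follows that
\[
|J(\bar\e,v)|\le C_{n_1}N^{-1/2}+C2^{-n_1}.
\]
Thus, at $\e=\bar\e$,
\begin{equation}\label{limit}
(1+\zeta\,\mathbf k\cdot\hat v)\,h=\cG/\nu+o(1),\qquad\text{uniformly for }\zeta_0\le\zeta\le2/|\mathbf k|.
\end{equation}

\emph{Step 2. Positivity.} At $\e=\bar\e$ the function $h$ is real. Define
\[
\underline h(\zeta)=\liminf_{k\to\infty}\ \inf_{\bar\e|v|^2\le\zeta}h(\bar\e,z_0,v),\qquad \zeta^*=\sup\big\{\zeta\le1/|\mathbf k|:\underline h(\zeta)>0\big\}.
\]
The function $\underline h$ is nonincreasing, and $\zeta^*\ge\zeta_0$ by \eqref{start}. Put $c_*=\frac12\underline h(\frac34\zeta^*)>0$. Let $\eta>0$ be small, and let $\zeta_0\le\zeta\le\zeta^*+\eta$.

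The quotient $\cG/\nu$ is the mean of $h'h'_*$ under the probability measure $\nu^{-1}\mu_*\dd\Pi$. Under this measure, the pair $(\bar\e|v'|^2,\bar\e|v'_*|^2)$ is asymptotically distributed as $(s\zeta,(1-s)\zeta)$, with $s$ uniform on $[0,1]$. We discard $|v_*|^2\ge N/2$ by \eqref{tail}. For large $k$ there are three cases.
\begin{itemize}
\item With probability at least $\frac14$, both components are at most $\frac34\zeta^*$. Then $h'h'_*\ge c_*^2$.
\item With probability at most $C\eta$, one component exceeds $\zeta^*-\eta$. Then $|h'h'_*|\le C$ by \eqref{bd}.
\item In all other cases $h'h'_*>0$, because $\underline h(\zeta^*-\eta)>0$.
\end{itemize}
Fix $\eta$ small. Then \eqref{limit} gives, for large $k$,
\[
(1+\zeta\,\mathbf k\cdot\hat v)\,h\ge c_*^2/8\qquad\text{for all }\hat v\text{ and all }\zeta_0\le\zeta\le\zeta^*+\eta.
\]
The first factor vanishes at $\zeta=1/|\mathbf k|$, $\hat v=-\mathbf k/|\mathbf k|$. So we must have $\zeta^*+\eta<1/|\mathbf k|$. That factor therefore lies in $(0,2)$, and $h\ge c_*^2/16$ on the whole range. With \eqref{start}, this gives $\underline h(\zeta^*+\eta)>0$, contrary to the definition of $\zeta^*$.

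Hence \eqref{slow} is false, and Theorem \ref{thm1} is proved. \hfill$\square$

\section{Gevrey Estimates for Analytic Flows}\label{sec5}

\subsection{The upper bound}
For a small $r_0\le1$ and a large $\Lambda\ge1$, let
\[
d=r_0-\Lambda|t|-|\im x|-|\im v|,\qquad \mathcal D=\{d>0\}\subset\C^7,\qquad [h]_n=\sup_{\mathcal D}\frac{d^n|h|}{W_n(\re v)}.
\]
For a function independent of $v$, the supremum may be taken at $v=0$. We choose $r_0$ so that Lemmas \ref{inverse} and \ref{first} apply to the parameters in \eqref{shift}. Until $\Lambda$ is fixed, constants do not depend on it.

We apply Cauchy's estimate on discs of radius $d/(2n+2)$, or $d/(\Lambda(2n+2))$ in the variable $t$. Since $|\nabla\log W_n|\le\sqrt n$, this gives
\begin{equation}\label{nagumo}
|\nabla_{x,v}h|+\Lambda^{-1}|\partial_th|\le C(n+1)d^{-n-1}W_n\,[h]_n.
\end{equation}
We construct the coefficients by induction, and set
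\[
m_n=[h_n]_n+[U_n]_n+[\phi_n]_n+[\nabla_x\phi_n]_n+[A_n]_n,\qquad \Sigma_n=\sum_{i=1}^{n-1}\binom ni^{-1}m_im_{n-i}.
\]

\emph{Step 1. The microscopic part.} Lemma \ref{first} and \eqref{h1} give $[h_1^\perp]_1\le C$. Let $n\ge2$. We estimate $g_{n-1}$ on each slice $\im v=\text{const}$. We use \eqref{W}, \eqref{Gamma}, \eqref{nagumo} and the inequality $(|v|^2+n)W_{n-1}\le W_n$, to obtain
\[
|g_{n-1}|\le C\langle\re v\rangle d^{-n}W_n\,(\Lambda m_{n-1}+\Sigma_{n-1}+\Sigma_n).
\]
By \eqref{shift} and Lemma \ref{inverse},
\begin{equation}\label{micro}
[h_n^\perp]_n\le C(\Lambda m_{n-1}+\Sigma_{n-1}+\Sigma_n).
\end{equation}

\emph{Step 2. The potential.} This step is needed only for $\tau=1$. Since $nA_n=\sum_{i=1}^ni\phi_iA_{n-i}$, the Poisson equation reads
\[
(e^{\phi_0}-\Delta)\phi_n=\rho_n-e^{\phi_0}\sum_{i=1}^{n-1}\frac in\,\phi_iA_{n-i}.
\]
For fixed $t$ and $\im x$, the coefficient $e^{\phi_0}$ is within $Cr_0$ of a real function with a positive lower bound. The maximum principle and a Neumann series show that $(e^{\phi_0}-\Delta)^{-1}$ is bounded from $C_b(\R^3)$ to $C_b^1(\R^3)$. It depends holomorphically on $t$ and on complex translations of $x$. So $\phi_n$ is an affine function of $U_n$, and by \eqref{W},
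\begin{equation}\label{pot}
[\phi_n]_n+[\nabla_x\phi_n]_n+[A_n]_n\le C([U_n]_n+\Sigma_n).
\end{equation}

\emph{Step 3. The moments.} The condition $\int\psi\mu g_n\dd v=0$ is the system
\begin{equation}\label{moments}
\partial_tU_n+\nabla_x\cdot\int v\otimes\psi\,F_n\dd v+\tau\sum_{i+j=n}\nabla_x\phi_i\cdot\int(\nabla_v\psi)F_j\dd v=0.
\end{equation}
By \eqref{split}, the flux is linear in $U_n$ and $h_n^\perp$. The last integral is linear in $U_j$. Integrate \eqref{moments} along the segment from $0$ to $t$, and use
\[
\int_0^{|t|}(n+1)(d+\Lambda s)^{-n-1}\dd s\le\frac{2}{\Lambda}\,d^{-n}.
\]
With \eqref{nagumo} and \eqref{pot}, this gives
\[
[U_n]_n\le C_1^n+\frac C\Lambda\big([U_n]_n+[h_n^\perp]_n+\Sigma_n\big),
\]
where $C_1^n$ bounds the data. Fix $\Lambda\ge2C$. The same estimate shows that the integrated equation is a contraction, which constructs $U_n$.

Combining these bounds, we get $m_1<\infty$ and
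\[
m_n\le C(C_1^n+m_{n-1}+\Sigma_{n-1}+\Sigma_n),\qquad n\ge2.
\]
Note that $\sum_{i=1}^{n-1}\binom ni^{-1}\le1$. Induction gives $m_n\le C_2C_3^{n-1}$, if we choose first $C_2$ and then $C_3$ large. Set $T=r_0/(2\Lambda)$ and $\mathcal D'=\{d>r_0/2\}$. We have proved \eqref{gevrey}. For some $a>0$, we have also proved
\begin{equation}\label{complexbound}
e^{2a|\re v|^2}|F_n|+|\phi_n|+|\nabla_x\phi_n|\le(C_0n)^n\qquad\text{on }\mathcal D',\quad n\ge1.
\end{equation}

\subsection{Divergence almost everywhere}
The upper bound in \eqref{ae} follows from \eqref{complexbound}. Suppose that the lower bound fails on a set $Z$ of positive measure. The functions
\[
u_n(z,y)=\frac1n\log\Big(\frac1{n!}\int_{\R^3}|F_n(z,v+y)|\dd v\Big)
\]
are plurisubharmonic and uniformly bounded above on the convex set $\mathcal D'$. They tend to $-\infty$ on $Z\times\R^3$, which is not pluripolar. By Proposition \ref{psh}, they tend to $-\infty$ locally uniformly.

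Choose a real $z_0$ with $\nabla_x\theta_0(z_0)\ne0$. By the mean value inequality in $v$, we get $\sup|F_n|^{1/n}=o(n)$, where $z$ ranges over a complex neighborhood of $z_0$ and $v$ over a thin strip. Taking the geometric mean with \eqref{complexbound}, we get the same for $e^{a|\re v|^2}|F_n|$.

If $\tau=1$, it remains to bound the field. By Cauchy's estimate and the momentum equation in \eqref{moments}, for every $\eta>0$ we have, near $z_0$,
\[
|\nabla_x\phi_n|\le C_\eta\eta^nn!+C_\eta\sum_{j=1}^n\eta^jj!\,|\nabla_x\phi_{n-j}|.
\]
Since $\sum_{j=1}^{n-1}\binom nj^{-1}\to0$, the sequence $\sup|\nabla_x\phi_n|/(\eta^nn!)$ is bounded. Thus $\cN_n^{1/n}=o(n)$ on a neighborhood of $z_0$, which contradicts Theorem \ref{thm1}. This proves Theorem \ref{thm2}. \hfill$\square$

\section{$W^{1,\infty}$ Estimates for the Remainder}\label{sec6}

We prove Theorem \ref{thm3}. Take $a$ from \eqref{complexbound}, and define
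\[
\|R\|_X=\|\varpi_{3,a}R\|_\infty+\|\varpi_{2,a}\nabla_{x,v}R\|_\infty.
\]

\emph{Step 1. The approximate solution.} Let $\delta\le1/(6C_0)$ and $|t|\le T/2$. Let $\cE$ be the residual \eqref{res} of $[F^{\rm app},\phi^{\rm app}]$. If $\tau=1$, let $\cE'=\Delta\phi^{\rm app}-e^{\phi^{\rm app}}+\int F^{\rm app}\dd v$; otherwise let $\cE'=0$.

Keep the number of terms fixed, and replace $\e$ by a complex $\e'$ with $|\e'|\le3\e$. By \eqref{complexbound}, the sums and their derivatives remain bounded, with Gaussian decay in $v$. Both residuals vanish at $\e'=0$ to order greater than $\delta/\e$. By the Schwarz lemma, they are $O(3^{-\delta/\e})$.

If $\delta$ is small, \eqref{gevrey} also gives $F^{\rm app}\ge\mu/2$ for $|v|^2\le c/\e$. So $R^{\rm in}=\max\{-F^{\rm app}(0),0\}$ is supported in $|v|^2\ge c/\e$. Hence, for some $c_1>0$ and all small $\e$,
\[
\|\cE\|_X+\|\cE'\|_{C^1}+\|R^{\rm in}\|_X\le e^{-2c_1/\e}.
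\]

\emph{Step 2. An invariant set.} For a large $L$, put $T_1=\min\{T/2,c_1/(2L)\}$. Let $\mathcal Z$ be the set of continuous $G\ge0$ such that
\[
\|G(t)-F^{\rm app}(t)\|_X\le e^{(Lt-c_1)/\e},\qquad0\le t\le T_1.
\]
It contains $\max\{F^{\rm app},0\}$. For $G\in\mathcal Z$ we have $\nu[G]\ge c\lv$. The operator $e^{\phi^{\rm app}}-\Delta$ is invertible from $C^{2,1/2}_b$ to $C^{0,1/2}_b$. So the implicit function theorem gives a solution $\phi_G$ of the Poisson equation with
\[
\|\phi_G-\phi^{\rm app}\|_{C^2}\le Ce^{(Lt-c_1)/\e}.
\]
By the maximum principle, $\|\phi_{G_1}-\phi_{G_2}\|_{C^1}\le C\|\varpi_{2,a}(G_1-G_2)\|_\infty$. If $\tau=0$, we take $\phi_G=0$.

Let $D_G=\partial_t+v\cdot\nabla_x-\tau\nabla_x\phi_G\cdot\nabla_v$. Let $\tilde G\ge0$ solve
\[
\e D_G\tilde G+\nu[G]\tilde G=Q^+(G,G),\qquad\tilde G(0)=\max\{F^{\rm app}(0),0\}.
\]
The difference $R=\tilde G-F^{\rm app}$ satisfies
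\begin{align*}
\e D_GR+\nu[G]R={}&Q^+(G,G)-Q^+(F^{\rm app},F^{\rm app})-\nu[G-F^{\rm app}]F^{\rm app}\\
&+\e\tau\nabla_x(\phi_G-\phi^{\rm app})\cdot\nabla_vF^{\rm app}-\cE.
\end{align*}
By \eqref{Qplus} and the Leibniz rule for $Q^+$, the right side has $X$ norm at most $Ce^{(Lt-c_1)/\e}$. The bound $\e|D_G\log\varpi_{k,a}|\le\nu[G]$ lets us carry the weights along characteristics. Differentiating the equation produces the commutators $\e\nabla_xR$, $\e\nabla_x^2\phi_G\nabla_vR$ and $R\,\nabla_{x,v}\nu[G]$. With the weight $\varpi_{2,a}$, they are bounded by $C\|R\|_X$. Thus
\[
\|R(t)\|_X\le\|R^{\rm in}\|_X+\frac C\e\int_0^t\Big(\|R(s)\|_X+e^{(Ls-c_1)/\e}\Big)\dd s,
\]
with $C$ independent of $L$. For large $L$, Gronwall's inequality gives $\tilde G\in\mathcal Z$.

\emph{Step 3. Contraction.} For $G_1,G_2\in\mathcal Z$, the function $(\e D_{G_1}+\nu[G_1])(\tilde G_1-\tilde G_2)$ equals
\[
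Q^+(G_1,G_1)-Q^+(G_2,G_2)-\nu[G_1-G_2]\tilde G_2+\e\tau\nabla_x(\phi_{G_1}-\phi_{G_2})\cdot\nabla_v\tilde G_2.
\]
Since $\|\tilde G_2\|_X\le C$, this is bounded by $C\varpi_{2,a}^{-1}\|\varpi_{2,a}(G_1-G_2)\|_\infty$. So for large $L$, the map $G\mapsto\tilde G$ is a contraction in the norm $\sup_te^{-Lt/\e}\|\varpi_{2,a}\,\cdot\,\|_\infty$. The set $\mathcal Z$ is complete in this norm. The fixed point is the required solution, and Theorem \ref{thm3} holds with any $c<c_1/2$. \hfill$\square$

\appendix
\section{The linearized collision operator}

\begin{proposition}[\cite{Grad2}; see also \cite{CIP}, Chapter 7]\label{grad}
Let $\mu$ be a real Maxwellian. Then $\cL$ is symmetric on $L^2(\mu\dd v)$, and its null space is spanned by the components of $\psi$. If $\mathbf P$ is the orthogonal projection onto that space, then
\[
\int h\,\cL h\,\mu\dd v\ge c\int|h-\mathbf Ph|^2\nu\mu\dd v.
\]
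Moreover,
\[
(\nu h-\cL h)(v)=\mu(v)^{-1/2}\int k(v,w)\mu(w)^{1/2}h(w)\dd w,\qquad\sup_v\int k(v,w)^2\dd w\le C.
\]
By scaling and translation, the constants are uniform for parameters in a compact set.
\end{proposition}

\section{Subharmonic and plurisubharmonic functions}

\begin{proposition}[\cite{Hormander}, Chapters 3 and 4; \cite{BT}]\label{psh}
Let $u_k$ be plurisubharmonic on a connected open subset of $\C^m$, and locally uniformly bounded above. Then either $u_k\to-\infty$ locally uniformly, or a subsequence converges in $L^1_{\rm loc}$ to a plurisubharmonic function $u\not\equiv-\infty$. Along such a subsequence:
\begin{enumerate}
\item $\limsup u_k(w_k)\le u(w)$ whenever $w_k\to w$;
\item $\limsup u_k=u>-\infty$ outside a pluripolar set (a polar set if $m=1$).
\end{enumerate}
A subset of $\R^m$ of positive Lebesgue measure is not pluripolar. A subharmonic function that is bounded above on $\C$ is constant.
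\end{proposition}

\begin{proposition}\label{twoconst}
Let $G$ be holomorphic on $\{y\in\C^3:|y|\le\sigma\}$. Suppose that $|G|\le e^L$ there, with $L\ge1$, and that $|G|\le1$ at real points. Then $|\nabla G(0)|\le CL/\sigma$.
\end{proposition}
\begin{proof}
On each coordinate line, the two-constants theorem on the two half-discs gives $|G(y)|\le e^{CL|\im y|/\sigma}$ for $|y|\le\sigma/2$. Apply Cauchy's estimate with radius $\sigma/(2L)$.
\end{proof}

\end{document}
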